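\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[The Milnor radius in $\mu$-constant families]{Polar curves and the Milnor radius in $\mu$-constant families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a family of isolated hypersurface singularities with constant Milnor number can fail to have a uniform Milnor radius in every system of coordinates. The obstruction is read from the polar curves of the family.
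\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Milnor radius in families of isolated hypersurface singularities. Each member $X_s=f_s^{-1}(0)\subset\C^n$ of such a family is transverse to all small spheres about the origin, and is a cone inside them. The family has a {\it uniform Milnor radius} if the meaning of ``small'' does not depend on $s$. Otherwise, points where $X_s$ is tangent to a sphere run into the origin as $s\to0$. An arc of such points is called a {\it vanishing fold}. The question we settle, which goes back to the work of Oka (\cite{Ok1}) and O'Shea (\cite{OS}), is whether a constant Milnor number is enough to give a uniform radius.

There is a uniform radius if the family is Whitney equisingular, which is the case when Teissier's sequence $\mu^*$ is constant (\cite{T}). There is also one for weighted homogeneous families (\cite{Ok1}, \cite{OS}), and for non-degenerate families with fixed Newton boundary (\cite{Ok2}). In particular the example of Brian\c con and Speder (\cite{BS}), which is not Whitney equisingular, has one. Tangency to spheres is not preserved by changes of coordinates, so the fair form of the question asks for a uniform radius in {\it some} system of coordinates. To our knowledge this has remained open.

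The main theorems on $\mu$-constant families are built around the lack of such a radius. L\^e and Ramanujam (\cite{LR}) compare a small sphere with a large one by the $h$-cobordism theorem, which excludes $n=3$. That case was treated recently in \cite{OA} by simultaneous resolution. Fern\'andez de Bobadilla and Pe\l ka (\cite{FP}) prove equimultiplicity by working at radius zero. Peters (\cite{Pe}) proves that the links are contactomorphic, under the assumption that there are no vanishing folds.

We show that the answer is no, for every $n\ge3$. The simplest of our examples is
$$f_s=z^5+s\,y^5z^2+y^7z+xy^8+x^{25},$$
which has $\mu=704$ for all small $s$. If $3<\alpha<4$, the part of $X_s$ in a ball of radius about $|s|^\alpha$ has the homotopy type of a circle. Multiplying the radius by a constant does not affect this, so no change of coordinates can remove the folds. Neither can a change of embedding or of metric.

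The method uses two facts that also appear in the paper of Gaffney and Rangachev (\cite{GR}), which builds on \cite{G}. There the jump in a multiplicity attached to the fibers counts the sheets of a polar curve, and the number of sheets is the difference between the topology of a nearby fiber and that of its hyperplane slice. We use the first fact in the given family, to be sure of having found every branch of the polar curves. We use the second after rescaling by a power of $s$, which keeps only the branches that approach the origin faster than that power. Constancy of $\mu$ says that an alternating sum of degrees of polar curves is zero. A uniform Milnor radius forces this sum to be zero at every scale, and we construct families in which it is not.

The other ingredients are classical. The attaching of cells along polar curves is due to L\^e (\cite{L1}, \cite{L2}), and sorting polar branches by their rates is familiar from Teissier's polar quotients and L\^e's carrousel. Our families are obtained from ones of Brian\c con--Speder type by adding a monomial of higher weight.

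Since folds cannot always be avoided, we also ask what survives of the theorem of Peters without his hypothesis. We prove that for $n\ge4$ the links are contactomorphic as soon as one polar curve is empty. This covers every $\mu$-constant family after one square is added to it. The proof rests on the $h$-cobordism theorem of Cieliebak and Eliashberg (\cite{CE}).

Here is the plan of the paper. In section 2 we fix notation, and recall the facts about polar curves and Thom's condition that we need. In section 3 we introduce the fiber at scale $\alpha$ and build it out of cells. In section 4 we compute the polar curves of a series of families of surfaces. In section 5 we draw the general consequences for vanishing folds and for links. Section 6 contains the main result, Theorem \ref{main}.

\section{Milnor radii, polar curves and Thom's condition}

Let $F\colon(\C^n\times\C,0)\to(\C,0)$ be holomorphic, and put $f_s(u)=F(u,s)$. We assume throughout that $f_s(0)=0$, and that $f_s$ has an isolated critical point at $0$ whose Milnor number is independent of $s$. By conservation of number, $0$ is then the only critical point of $f_s$ in a fixed ball. We write $\cX=F^{-1}(0)$ and $X_s=f_s^{-1}(0)$. The closed ball and the sphere of radius $r$ about $0$ are $B(r)$ and $S(r)$.

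\begin{definition}
A {\it distance function} is a real function $\rho(u,s)=\rho_s(u)$ defined near the origin, such that $\rho_s$ is smooth off $u=0$, and
$$c|u|\le\rho_s(u)\le C|u|$$
for some positive constants $c$ and $C$. The family has a {\it uniform Milnor radius for $\rho$} if there is $r>0$ such that, for all small $s$, the function $\rho_s$ has no critical point on $X_s\cap\{0<\rho_s\le r\}$.
\end{definition}

The Euclidean norm in any smooth coordinates along the $s$-axis is a distance function, even if the coordinates depend on $s$. So is the distance to the origin in any Riemannian metric, or in any other embedding. If $\rho_s$ has no critical point on $X_s\cap\{0<\rho_s\le r\}$, then $X_s\cap\{\rho_s\le r\}$ is a cone, hence contractible.

Next we recall the polar curves. Take independent linear forms $\ell_1,\dots,\ell_{n-1}$ on $\C^n$, and for $0\le k\le n-1$ set
$$V_k=\{\ell_{k+1}=\dots=\ell_{n-1}=0\},\qquad X^k_s=X_s\cap V_k .$$
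Thus $V_{n-1}=\C^n$ and $\dim X^k_s=k$. We put $V_{-1}=\{0\}$. Assume that each $f_0|V_k$ has an isolated critical point. Let $\mu^{k+1}(s)$ be the Milnor number of $f_s|V_k$ at $0$, with $\mu^0=1$, and let $\Delta\mu^j=\mu^j(0)-\mu^j(s)$ for small $s\ne0$.

Let $I_k$ be the ideal on $V_k\times\C$ generated by $F$ and by its $k$ partial derivatives along $V_{k-1}$. The {\it polar curve} $\Gamma_k$ is the union of the components of $V(I_k)$ other than the $s$-axis, taken with their multiplicities. Suppose that $k\ge1$ and that $X^k_s$ is smooth off $0$. Then the points of $\Gamma_k$ over $s$ are the critical points of $\ell_k$ on $X_s^k-\{0\}$, each counted with its Milnor number. The points of $\Gamma_0$ over $s$ are those of $X^0_s-\{0\}$.

The following is the case of the Multiplicity Polar Theorem (\cite[section 2]{GR}) in which the smaller module is a Jacobian ideal and the larger one is free.

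\begin{prop}\label{degree}
The curve $\Gamma_k$ is finite over the $s$-axis, of degree $\Delta\mu^{k+1}+\Delta\mu^k$.
\end{prop}

\begin{proof}
By \cite[II.1.2]{T}, the colength at $0$ of the restriction of $I_k$ to the fiber over $s$ is $\mu^{k+1}(s)+\mu^k(s)$. Since $I_k$ has $k+1$ generators in $k+2$ variables, $V(I_k)$ is a complete intersection curve, finite and flat over the $s$-axis. Its degree is the colength for $s=0$, and the contribution of the $s$-axis is the colength for $s\ne0$.
\end{proof}

We will use the following consequence of the curve selection lemma (cf. \cite[section 3]{M}). Let $\Sigma$ be a stratum of an analytic germ at $0$, and let $\ell$ be a linear form. Then:

\smallskip
\noindent $(*)$ {\it On a fixed punctured neighborhood of $0$ in $\Sigma$, none of the functions $|v|^2+K|\ell|^2$, $K\ge0$, has a critical point, and $\ell$ has no critical point where $\ell\ne0$.}
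\smallskip

\noindent Indeed, along a real analytic arc leaving the origin, the derivative of $|v|^2$ is positive and that of $|\ell|^2$ is non-negative. Also, $\ell$ is constant along an arc of its critical points.

Setup: $\cY\subset(\C^N\times\C,0)$ is an analytic germ, with coordinates $(v,\tau)$, which contains the $\tau$-axis and has no component in $\tau=0$. Away from $Y_0$ and the $\tau$-axis it is smooth, and $\tau$ is a submersion on it. By \cite{H}, we can stratify $Y_0$ so that Thom's condition holds: any limit of tangent spaces to the fibers $Y_\tau$, at a point of a stratum of $Y_0-\{0\}$, contains the tangent space to that stratum. We call a linear form $\ell$ {\it admissible} if $\{\ell=0\}$ is transverse to the strata of $Y_0-\{0\}$ near $0$. A general form is admissible.

\begin{lem}\label{boundary}
Suppose $\ell$ is admissible. There is $\ep_0>0$ such that, given $0<\ep'<\ep\le\ep_0$, the following hold for all sufficiently small $\tau\ne0$.

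A) The inclusion $Y_\tau\cap B(\ep')\subset Y_\tau\cap B(\ep)$ is a homotopy equivalence.

B) Near $Y_\tau\cap S(\ep)$ there is a smooth vector field $\theta$ on $Y_\tau$ such that $\theta|v|^2>0$, and such that $\theta|\ell|^2>0$ wherever $\ell\ne0$.
\end{lem}

\begin{proof}
Choose $\ep_0$ so that in $B(\ep_0)$ the transversality holds, and $(*)$ holds for all the strata of $Y_0$ and for their intersections with $\{\ell=0\}$. By Thom's condition and compactness, $|v|^2$ has no critical point on $Y_\tau\cap\{\ep'\le|v|\le\ep\}$ for small $\tau$. This proves A).

For B), let $q\in Y_0\cap S(\ep)$ lie in the stratum $\Sigma$. If $\ell(q)\ne0$, the differentials of $|v|^2$ and $|\ell|^2$ on $\Sigma$ at $q$ are non-zero and do not point in opposite directions, by $(*)$. So some tangent vector increases both functions. By Thom's condition, the same is true on $Y_\tau$ at all points near $q$.

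If $\ell(q)=0$, the map $(\ell,|v|^2)\colon\Sigma\to\C\times\R$ is a submersion at $q$. Hence it is a submersion on $Y_\tau$ near $q$, and there we can take a field with $\theta\ell=\ell$ and $\theta|v|^2=1$. For small $\tau$, finitely many of these neighborhoods cover $Y_\tau\cap S(\ep)$, and a partition of unity gives $\theta$.
\end{proof}

\section{The fiber at scale $\alpha$}

In this section we describe the part of $X_s$ inside a ball whose radius is a power of $|s|$.

Fix a positive rational number $\alpha=a/b$. Let $\cY$ be the germ at the origin of the closure of
$$\{(v,\tau):\ \tau\ne0,\ F(\tau^av,\tau^b)=0\}.$$
For $s=\tau^b\ne0$, multiplication by $\tau^a$ identifies $Y_\tau\cap B(\ep)$ with $X_s\cap B(\ep|s|^\alpha)$.

\begin{definition}
The {\it fiber at scale $\alpha$} is
$$M^\alpha=X_s\cap B(\ep|s|^\alpha),\qquad 0<|s|\ll\ep\ll1 .$$
\end{definition}

In other words, $M^\alpha$ is the Milnor fiber of $\tau$ on $\cY$. By Lemma \ref{boundary} A), replacing $\ep$ by a smaller constant induces a homotopy equivalence once $s$ is small enough. We also put $M^\alpha_k=M^\alpha\cap V_k$, so that $M^\alpha_{-1}=\{0\}$ and $M^\alpha_{n-1}=M^\alpha$.

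We choose $\ell_{n-1},\ell_{n-2},\dots,\ell_1$ in turn, each one general. By Bertini's theorem, $\cX\cap(V_k\times\C)$ is then smooth away from the $s$-axis and $\{s=0\}$. By curve selection, $s$ is a submersion there near the origin. So $X^k_s$ is smooth off $0$ in a fixed ball, for small $s\ne0$. The germ $\cY^k$ obtained by rescaling $\cX\cap(V_k\times\C)$ is therefore as in the setup of section 2, and we require $\ell_k$ to be admissible for it. We call such a flag {\it general for $\alpha$}.

Along a branch of $\Gamma_k$, the size of $u$ is comparable to $|s|^e$ for a positive rational number $e$, which we call the {\it exponent} of the branch. Let $p_k(\alpha)$ be the degree over the $s$-axis of the part of $\Gamma_k$ made of the branches with exponent greater than $\alpha$.

\begin{theorem}\label{cells}
Suppose the flag is general for $\alpha$, and $0\le k\le n-1$. Up to homotopy, $M^\alpha_k$ is obtained from $M^\alpha_{k-1}$ by attaching $p_k(\alpha)$ cells of dimension $k$.
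\end{theorem}

\begin{proof}
For $0<|s|\ll\ep\ll1$, a branch of $\Gamma_k$ has its points over $s$ inside $B(\ep|s|^\alpha)$ exactly when its exponent is greater than $\alpha$. This proves the case $k=0$.

Let $k\ge1$, and consider the function $|\ell_k|^2$ on $M^\alpha_k$. Its zero set is $M^\alpha_{k-1}$, and a sufficiently low sublevel set deformation retracts onto this zero set, since everything is compact and semianalytic. The only singular point of $M^\alpha_k$ is $0$, which lies in the zero set.

By Lemma \ref{boundary} B), applied to $\cY^k$, there is a gradient-like field for $|\ell_k|^2$ on $\{\ell_k\ne0\}$ which points outward along the boundary sphere. Its backward flow stays in the ball. So the homotopy type of the sublevel sets changes only at the interior critical points of $\ell_k$.

These are the points of $\Gamma_k$ in the ball. None of them lies on $\{\ell_k=0\}$, because $X^{k-1}_s$ is smooth off $0$. Perturb $\ell_k$ near each of them to a holomorphic Morse function. This gives $p_k(\alpha)$ critical points in all. At each one, $\log|\ell_k|$ is locally the real part of a holomorphic Morse function of $k$ variables, so the index is $k$.
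\end{proof}

\begin{cor}\label{euler}
We have $\displaystyle\chi(M^\alpha)=1+\sum_{k=0}^{n-1}(-1)^kp_k(\alpha)$.
\end{cor}

\begin{proof}
Start from $M^\alpha_{-1}=\{0\}$ and apply the theorem for each $k$.
\end{proof}

\begin{rem}
If $\alpha$ is smaller than all the exponents, then $p_k(\alpha)$ is the degree of $\Gamma_k$. By Proposition \ref{degree} the sum telescopes to $(-1)^{n-1}\Delta\mu^n$, which is $0$. So in a $\mu$-constant family the polar curves cancel in total. Nothing forces the branches which cancel to have the same exponent.
\end{rem}

\section{Computing the polar curves of a series of surfaces}

Now we construct families in which the exponents differ. Fix an integer $m\ge1$, put $d=(2m+3)(3m+2)$, and let
\begin{equation}\label{series}
f_s=z^{3m+2}+s\,y^{2m+3}z^{m+1}+y^{3m+4}z+xy^{3m+5}+x^d .
\end{equation}
The example of the introduction is the case $m=1$. We write the flag as $\ell_2=x-ay-bz$ and $\ell_1=y-cz$. All we assume in this section, until the last corollary, is that $a\ne0$.

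\begin{lem}\label{muconst}
The Milnor number of $f_s$ is independent of $s$, for small $s$.
\end{lem}

\begin{proof}
Give $x,y,z$ the weights $1,2m+1,2m+3$. The monomial $y^{3m+4}z$ has weight $d+1$, and the other four have weight $d$. For $s=0$ the part of weight $d$ is $z^{3m+2}+xy^{3m+5}+x^d$, which has an isolated critical point. Hence the same is true for small $s$. So $f_s$ is semi-quasihomogeneous with fixed weights and degree, and these determine the Milnor number (\cite[section 12]{AGV}).
\end{proof}

\begin{lem}\label{degrees}
The curve $\Gamma_0$ is empty, and $\Gamma_1$ and $\Gamma_2$ have degree $1$.
\end{lem}

\begin{proof}
On the line $V_0$ the function $f_s$ has order $3m+2$ for every $s$, so $\Delta\mu^1=0$. On the plane $V_1$ it becomes
$$g_s=z^{3m+2}+s\,y^{2m+3}z^{m+1}+y^{3m+4}z+(ay+bz)y^{3m+5}+(ay+bz)^d .$$
Recording exponents in the order $(y,z)$, the Newton boundary of $g_0$ has vertices
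$$(0,3m+2),\qquad(3m+4,1),\qquad(3m+6,0).$$
For $s\ne0$ the vertex $(2m+3,m+1)$ is inserted after the first of these. The three segments then have slopes
$$-\frac{2m+1}{2m+3},\qquad-\frac{m}{m+1},\qquad-\frac12 .$$
The polynomial on each edge is a binomial, with one exception. If $m=1$ and $s\ne0$, the last two segments form a single edge, with polynomial $y^5(sz^2+y^2z+ay^4)$. This has no multiple factor in the torus when $4as\neq1$. So $g_s$ is convenient and non-degenerate for all small $s$.

By Kouchnirenko's formula (\cite{K}), $\Delta\mu^2$ is twice the area between the two Newton boundaries. That region is the triangle with vertices $(0,3m+2)$, $(2m+3,m+1)$ and $(3m+4,1)$, so
\begin{equation}\label{unimodular}
\Delta\mu^2=(2m+1)(3m+4)-(2m+3)(3m+1)=1 .
\end{equation}
Since $\Delta\mu^3=0$, the result follows from Proposition \ref{degree}.
\end{proof}

Because of this lemma, it is enough to exhibit one branch of each polar curve.

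\begin{theorem}\label{exponents}
The curve $\Gamma_2$ has exponent $3$, and $\Gamma_1$ has exponent $3m+1$.
\end{theorem}

\begin{proof}
Put $D=(3m+2)(3m+4)$ and substitute
$$x=s^3\xi,\qquad y=s^{3m+1}\eta,\qquad z=s^{3m+4}\zeta .$$
Each of the first four terms of (\ref{series}) acquires exactly the factor $s^D$. So $f_s=s^D\Phi$, where
$$\Phi=\zeta^{3m+2}(1+P+Q+R)+s^{3d-D}\xi^d,$$
$$P=\frac{\eta^{2m+3}}{\zeta^{2m+1}},\qquad Q=\frac{\eta^{3m+4}}{\zeta^{3m+1}},\qquad R=\frac{\xi\eta^{3m+5}}{\zeta^{3m+2}} .$$
Here $3d>D$. By (\ref{unimodular}), $(P,Q)$ are coordinates on the torus $\eta\zeta\ne0$, and $(P,Q,R)$ are coordinates on the torus $\xi\eta\zeta\ne0$.

The equations of $\Gamma_2$ are $f_s=(\partial_y+a\partial_x)f_s=(\partial_z+b\partial_x)f_s=0$. For $s\ne0$ they become
$$\Phi=0,\qquad\Phi_\eta+as^{3m-2}\Phi_\xi=0,\qquad\Phi_\zeta+bs^{3m+1}\Phi_\xi=0 .$$
At $s=0$, on the torus and up to units, these are the linear equations
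\begin{align*}
1+P+Q+R&=0,\\
(2m+3)P+(3m+4)Q+(3m+5)R&=0,\\
(3m+2)+(m+1)P+Q&=0 .
\end{align*}
They have the unique solution $(P,Q,R)=(-3,1,1)$, which lies in the torus. By the implicit function theorem it extends to a holomorphic solution $(\xi(s),\eta(s),\zeta(s))$ with $\xi(0)\ne0$. This is a branch of $\Gamma_2$ of exponent $3$, and by Lemma \ref{degrees} there is no other.

The equations of $\Gamma_1$ are $g_s=(\partial_z+c\partial_y)g_s=0$. With the same substitution for $y$ and $z$ we get $g_s=s^D\Psi$, where $\Psi$ is a polynomial and
$$\Psi\equiv\zeta^{3m+2}(1+P+Q)\pmod s .$$
This is because $y^{3m+6}$ has order $D+3m-2$ in $s$, and the remaining terms have higher order. The equations become $\Psi=\Psi_\zeta+cs^3\Psi_\eta=0$. At $s=0$ they reduce on the torus to
$$1+P+Q=0,\qquad(3m+2)+(m+1)P+Q=0 .$$
The unique solution is $P=-(3m+1)/m$, $Q=(2m+1)/m$, and again it extends to small $s$. On the resulting branch, $y$ has order $3m+1$ and $z$ has order $3m+4$, while $x=ay+bz$. So its exponent is $3m+1$, and by Lemma \ref{degrees} it is all of $\Gamma_1$.
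\end{proof}

\begin{cor}\label{circle}
Let $\alpha$ be rational with $3<\alpha<3m+1$, and let the flag be general for $\alpha$. Then $M^\alpha$ has the homotopy type of a circle, and $M_1^\alpha\subset M^\alpha$ is a homotopy equivalence.
\end{cor}

\begin{proof}
We have $p_0(\alpha)=0$, $p_1(\alpha)=1$ and $p_2(\alpha)=0$. Now apply Theorem \ref{cells}.
\end{proof}

\section{Consequences for equisingularity--vanishing folds and the contact type of the link}

In this section we return to an arbitrary $\mu$-constant family. We first show that the polar curves give an obstruction to a uniform Milnor radius which does not depend on the distance function.

\begin{theorem}\label{criterion}
Suppose that $\chi(M^\alpha)\ne1$ for some $\alpha$; equivalently, that $\sum_k(-1)^kp_k(\alpha)\ne0$. Let $\rho$ be any distance function. Then for all small $s\ne0$, the function $\rho_s$ has a critical point on $X_s$ with $0<\rho_s\le|s|^\alpha$.
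\end{theorem}

\begin{proof}
Choose $C>c$ with $c|u|\le\rho_s\le C|u|$. Take $\ep$ small, with $c\ep\le1$, and put $\ep'=c\ep/C$ and $r=c\ep|s|^\alpha$. Then
$$X_s\cap B(\ep'|s|^\alpha)\ \subset\ X_s\cap\{\rho_s\le r\}\ \subset\ X_s\cap B(\ep|s|^\alpha).$$
For small $s$ the composite inclusion is a homotopy equivalence, by Lemma \ref{boundary} A). If $\rho_s$ had no critical point on $X_s\cap\{0<\rho_s\le r\}$, the middle space would be contractible. Then $M^\alpha$ would be contractible too, and its Euler characteristic would be $1$.
\end{proof}

We now turn to the links. The link of an isolated singularity carries the contact structure given by its complex tangencies, which is independent of the small radius and of the coordinates (\cite{V}). With a uniform Milnor radius, Gray's theorem shows that the links in a family are contactomorphic. In general we only have a Stein cobordism between them.

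We will use the following result (\cite[Corollary 14.2]{CE}). Suppose a Weinstein cobordism of real dimension $2k>4$ is diffeomorphic to a product, and all its critical points have index less than $k$. Then it is homotopic, through Weinstein cobordisms, to one without critical points. In particular its two ends are contactomorphic.

\begin{theorem}\label{contact}
Let $n\ge4$. Suppose there is a linear form $\ell$ such that the restrictions of the $f_s$ to $\{\ell=0\}$ also form a $\mu$-constant family of isolated singularities. Then the links of $X_0$ and $X_s$ are contactomorphic for all small $s$.
\end{theorem}

\begin{proof}
Take $\ell_{n-1}=\ell$. By Proposition \ref{degree}, $\Gamma_{n-1}$ is empty. So $\ell$ has no critical point on $X_s-\{0\}$ in a fixed ball. Also $\ell$ is admissible for $\cY=\cX$, with strata $\{0\}$ and $X_0-\{0\}$.

Fix a small $\ep$, and then a small $s\ne0$. By Gray's theorem, $X_s\cap S(\ep)$ is contactomorphic to the link of $X_0$. By Lemma \ref{boundary} B), there is a field $\theta$ on a collar $X_s\cap\{\ep'\le|u|\le\ep\}$ with $\theta|u|^2>0$ and $\theta|\ell|^2\ge0$. Choose $\ep_1<\ep'$ so that $(*)$ holds on $X_s\cap B(\ep_1)$.

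Let $h$ be a smooth convex function on $[0,\ep^2)$ which is the identity on $[0,\ep'^2]$ and tends to infinity at $\ep^2$. For $K\ge0$, the function
$$\varphi_K=h(|u|^2)+K|\ell|^2$$
is a strictly plurisubharmonic exhaustion of $X_s\cap\{|u|<\ep\}$. Whatever $K$ is, its critical points other than $0$ lie in the compact set
$$A=X_s\cap\{\ep_1\le|u|\le\ep'\},$$
and they satisfy $|u|>\ep_1$.

We claim that for large $K$ the Hessian at each of these points is positive definite on a real subspace of dimension $n$. Since $d\ell\ne0$ on $A$, the product $K|\ell|$ is bounded at the critical points. So for large $K$ they lie in finitely many fixed, relatively compact charts covering $A\cap\{\ell=0\}$, in each of which $\ell$ is the first coordinate. In such a chart the Hessian is $H+2K|d\ell|^2$, where $H$ is the Hessian of $|u|^2$ and is bounded.

By strict plurisubharmonicity there is a fixed $\delta>0$ with $H(v)+H(iv)\ge2\delta|v|^2$. On $\ker d\ell$, which has complex dimension $n-2$, the span of the eigenvectors of $H$ with eigenvalue less than $\delta$ thus contains no complex line. Hence $H(v)\ge\delta|v|^2$ on a real subspace $E\subset\ker d\ell$ of dimension $n-2$. For large $K$ the Hessian is positive definite on $E\oplus\C\,\partial_\ell$, which proves the claim.

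Fix such a value $K_0$, and a number $L$ greater than the maximum of $\varphi_{K_0}$ on $A$. For $0\le K\le K_0$ set
$$W_K=X_s\cap\{\ep_1^2\le\varphi_K\le L\}.$$
Both boundary levels are regular for all these $K$. So the $W_K$ are diffeomorphic, and by Gray's theorem the contact types of their ends do not depend on $K$. For $K=0$ the ends are the links of $X_s$ and $X_0$. Moreover $W_0$ is the cobordism of L\^e and Ramanujam, which is a product since $n\ge4$ (\cite[proof of Theorem 2.1]{LR}).

Finally, a $C^2$-small perturbation makes $\varphi_{K_0}$ a strictly plurisubharmonic Morse function on $W_{K_0}$. By the claim, its indices are at most $(2n-2)-n=n-2$. Since $W_{K_0}$ has real dimension $2(n-1)>4$, the result of \cite{CE} applies.
\end{proof}

\begin{cor}\label{stable}
If $f_s$ is any $\mu$-constant family in at least three variables, then the links of $f_s+w^2$ are contactomorphic for all small $s$. The same holds for every $\mu$-constant family in at least four variables whose central member has multiplicity $2$.
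\end{cor}

\begin{proof}
For the first statement take $\ell=w$. The second reduces to the first by the splitting lemma with parameters.
\end{proof}

\section{$\mu$-constant families with vanishing folds in every system of coordinates}

In this section we combine the computation of section 4 with Theorem \ref{criterion}, and answer the question of the introduction.

\begin{theorem}\label{main}
Let $n\ge3$ and $m\ge1$, let $f_s$ be the family (\ref{series}), and put
$$\tilde f_s=f_s(x,y,z)+w_1^2+\dots+w_{n-3}^2 .$$
Then $\tilde f_s$ is a $\mu$-constant family on $\C^n$ which has no uniform Milnor radius for any distance function.

More precisely, let $\rho$ be a distance function and let $\alpha<3m+1$. For all small $s\ne0$, the function $\rho_s$ has a critical point on $\tilde f_s^{-1}(0)$ with $0<\rho_s\le|s|^\alpha$.
\end{theorem}

\begin{proof}
Adding squares does not change the Milnor number, so the family is $\mu$-constant by Lemma \ref{muconst}. After increasing $\alpha$, we may assume that it is rational and that $3<\alpha<3m+1$. By Theorem \ref{criterion} it suffices to show that the fiber $\tilde M^\alpha$ of $\tilde f_s$ at scale $\alpha$ has Euler characteristic different from $1$. For $n=3$ this is Corollary \ref{circle}, which gives $\chi(M^\alpha)=0$.

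Let $j=n-3\ge1$ and $r=\ep|s|^\alpha$, and project $\tilde M^\alpha$ to the space of $u=(x,y,z)$. The minimum of $|w|^2$ on the quadric $\sum w_i^2=t$ is $|t|$. So the image of the projection is
$$\Omega=\{u:\ |u|^2+|f_s(u)|\le r^2\}.$$
Since $f_s$ has multiplicity at least $5$, the function $|u|^2+|f_s(u)|$ increases along rays in $B(r)$ when $r$ is small. Hence $\Omega$ is star-shaped, and $\chi(\Omega)=1$.

The zero set of $f_s$ in $\Omega$ is $M^\alpha$. Over its points the fibers of the projection are contractible. Over the other points of $\Omega$ they have the homotopy type of $S^{j-1}$. All the fibers are compact and the projection is semialgebraic, so
$$\chi(\tilde M^\alpha)=\chi(M^\alpha)+\chi(S^{j-1})\bigl(1-\chi(M^\alpha)\bigr)=\chi(S^{j-1}).$$
This number is $0$ or $2$.
\end{proof}

When $\rho^2$ is real analytic, the curve selection lemma turns these critical points into a vanishing fold. The families are nevertheless topologically trivial, by \cite{Pa}, because they are linear in $s$. For $n\ge4$ their links are contactomorphic, by Corollary \ref{stable}.

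The monomial $y^{3m+4}z$ is responsible for the folds. Without it the family is weighted homogeneous, and the Euler field is tangent to each $X_s$ and transverse to all the spheres.

The gap between the exponents $3$ and $3m+1$ grows with $m$. We use this to show that the question still has a negative answer if distance functions may be distorted by any fixed H\"older exponent.

\begin{prop}
Let $\kappa\ge1$, and choose $m$ with $3m+1>3\kappa$. Then the family (\ref{series}) has no uniform Milnor radius for any function $\rho$ such that $\rho_s$ is smooth off $0$ and $c|u|^\kappa\le\rho_s(u)\le C|u|$.
\end{prop}

\begin{proof}
Choose rational numbers with $3<\alpha$ and $\kappa\alpha<\beta<3m+1$, and a flag which is general for both. For small $s$ we have
$$M^\beta\ \subset\ X_s\cap\{\rho_s\le C\ep|s|^\beta\}\ \subset\ M^\alpha .$$
With a uniform radius the middle space would be contractible, and the map $H_1(M^\beta)\to H_1(M^\alpha)$ would be zero.

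By Corollary \ref{circle}, this map is identified with $H_1(M_1^\beta)\to H_1(M_1^\alpha)$, and both groups are $\mathbb Z$. The function $|u|^2$ is strictly subharmonic on the smooth curve $X^1_s-\{0\}$. So $M_1^\alpha$ is obtained from $M_1^\beta$ by attaching cells of dimension at most $1$. The map on $H_1$ is therefore injective, a contradiction.
\end{proof}

Two things are not decided here. We do not rule out that each $\mu$-constant family has a uniform radius for some plurisubharmonic function adapted to it, such as a weighted norm, with $\kappa$ depending on the family. We also do not know whether Theorem \ref{contact} holds without its hypothesis on the hyperplane section.

\end{document}
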